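\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\let\eps=\varepsilon
\let\phi=\varphi
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{Counting monochromatic copies of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Ramsey's theorem, a positive proportion of the copies of a graph $H$ in
a large $2$-colored complete graph is monochromatic. The best proportion
that can be guaranteed is the Ramsey multiplicity constant $c_H$. Fox found
graphs with $m$ edges for which $c_H\leq 2^{-\Omega(m\log m)}$ and
conjectured that $c_H\geq 2^{-m^{1+o(1)}}$ always holds. We prove this
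conjecture in the form $c_H\geq 2^{-O(m\log^2 m)}$. The best earlier
exponent was of order $m^{4/3}\log^2 m$.
\end{abstract}
\maketitle

\section{Introduction}

All logarithms are to base $2$, and $[n]$ stands for $\{1,\dots,n\}$. A
\emph{homomorphism} from a graph $H$ to a graph $G$ is a map
$V(H)\to V(G)$ that sends edges to edges, and a \emph{labeled copy} of $H$
is an injective homomorphism. We write $t(H,G)$ for the probability that a
uniformly random map $V(H)\to V(G)$ is a homomorphism.

Let $H$ have $n$ vertices and $m$ edges, and let $M_H(N)$ be the least
number of monochromatic labeled copies of $H$ in a $2$-coloring of the
edges of $K_N$. The \emph{Ramsey multiplicity constant} of $H$ is
\begin{align*}
    c_H=\lim_{N\to\infty}\frac{M_H(N)}{N^n}.
\end{align*}
Averaging Ramsey's theorem over small subsets, as Erd\H{o}s \cite{E62} did,
shows that $c_H>0$. A random coloring shows that $c_H\leq 2^{1-m}$, and by a
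theorem of Goodman \cite{G59} this is an equality for the triangle. Equality
was conjectured for all cliques by Erd\H{o}s \cite{E62} and for all graphs by
Burr and Rosta \cite{BR80}. These conjectures were refuted by Thomason
\cite{T89} and Sidorenko \cite{S89}, respectively.

Fox \cite{F08} showed that the random coloring can be far from optimal. For
example, let $H$ be a clique of order $k$ with $k$ pendant edges at each
vertex. Split $K_N$ into $k-1$ equal parts, and color the edges inside the
parts red and all others blue. Every monochromatic copy of $H$ lies in a
single part, and hence
\begin{align}\label{eq:fox}
    c_H\leq (k-1)^{1-n}=2^{-\Omega(m\log m)}.
\end{align}
Fox conjectured that this is essentially the worst case, that is,
$c_H\geq 2^{-m^{1+o(1)}}$ for every graph with $m$ edges (see also
\cite[Section 2.6]{CFS15}). The best bound known to us is due to Conlon, Fox
and Sudakov \cite{CFS20}, who proved that
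\begin{align*}
    c_H\geq 2^{-O(m^{4/3}\log^2 m)}.
\end{align*}
Recently Dragani\'c and Sudakov \cite{DS26} showed that
$c_H\geq 2^{-O(\Delta n)}$ when $H$ has maximum degree $\Delta$, which
settles the case of nearly regular graphs. They also solved the problem for
every fixed number of colors greater than two, where the extremal value
turns out to be $2^{-\Theta(m^{3/2})}$. The original two-color conjecture
is left open in their work; see \cite[Section 1.5.2]{DS26}. Our main result
confirms it.

\begin{thm}\label{thm:main}
If $H$ is a graph with $m\geq 1$ edges and maximum degree $\Delta$, then
\begin{align*}
    c_H\geq 2^{-400\,m\log^2(4\Delta)}.
\end{align*}
\end{thm}

Since $\Delta\leq m$, the exponent is $O(m\log^2 m)$. By \eqref{eq:fox} it
is optimal up to one factor of $\log m$, which we are not able to remove.

Our second result concerns a single graph. Call a graph $G$ on $N$ vertices
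\emph{$(\eps,p)$-dense} if every set $R$ of at least $\eps N$ vertices spans
at least $p|R|^2/2$ edges. Kohayakawa, Nagle, R\"odl and Schacht
\cite{KNRS10} asked whether such a graph must satisfy
$t(H,G)\geq p^{m}-o(1)$ as $\eps\to 0$. Counting cliques gives the exponent
$\binom n2$ in place of $m$, and for $p\leq 1/2$ the method of \cite{DS26}
gives $O(\Delta n)$. Both can be much larger than $m$ when the degrees of
$H$ are uneven. We come within a logarithmic factor of $m$ for every $H$.

\begin{thm}\label{thm:dense}
Let $H$ be a graph with $m\geq 1$ edges and maximum degree $\Delta$, let
$0<p\leq 1/2$, and put $\eps=(p/2)^{24\Delta\log(2\Delta)}$. Then every
$(\eps,p)$-dense graph $G$ satisfies
\begin{align*}
    t(H,G)\geq (p/2)^{400\,m\log(2\Delta)}.
\end{align*}
\end{thm}

Our plan has parallels in the work of Basu, R\"odl and Sales \cite{BRS24} on
colorings of triangles. They chase neighborhoods to obtain a dense family of
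monochromatic cliques, and then embed the target graph using this family
rather than the coloring. In a second argument they double a monochromatic
structure in order to gain freedom for the vertices attached to it. We take
similar steps at every scale of the degree sequence of $H$. Within one scale we use an
entropy version of the embedding algorithm of Dragani\'c and Sudakov
\cite{DS26}, which spends one vertex of a clique per round. The new
ingredient is a random binary tree of cliques, which lets us pass from one
scale to the next without loss.

Section \ref{sec:outline} sketches the proof and fixes notation. The tree of
cliques is built in Section \ref{sec:frames}. Theorems \ref{thm:main} and
\ref{thm:dense} are proved in Sections \ref{sec:main} and \ref{sec:dense}.
Two lemmas that are standard or adapted from earlier work are proved in the
appendices.

\section{Proof Outline and Notation}\label{sec:outline}

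\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We construct a random monochromatic homomorphism of $H$, one vertex at a
time, and bound its entropy from below. This way of counting is familiar
from work on Sidorenko's conjecture and related inequalities
\cite{KR11,Sz14}. Say that a vertex \emph{costs} $c$ if its image has $c$
bits less entropy than a uniformly random vertex. It is enough to ensure that
a vertex of degree $d$ costs $O(d\log^2\Delta)$. There are three steps.
\begin{enumerate}[label=\upshape(\Roman*)]
    \item\label{I} We build a random binary tree whose nodes at level $s$
    carry a red and a blue clique, each of order about $2^s$ and complete to
    the cliques of its own color below it (Lemma \ref{lem:frame}). The
    cliques are found by the neighborhood chasing of Erd\H{o}s and Szekeres
    \cite{ES35}. If the construction stops early, then one color is almost
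    complete on a large set, and all vertices of high degree can be placed
    there. Dichotomies of this kind go back to \cite{ES72,GRR00}.
    \item\label{II} We embed $H$ from high degrees to low degrees. The
    vertices of degree about $2^s$ are embedded with the help of a clique at
    level $s$ (Lemma \ref{lem:class}).
    \item\label{III} An expensive vertex may reveal much about the cliques
    that are still to be used, and this could make its neighbors of low
    degree expensive too. So after each level we discard one of the two
    subtrees at random. This halves the information revealed, just as the
    degrees halve (Lemma \ref{lem:embedding}). Independent test vertices
    serve a similar purpose in dependent random choice \cite{FS11}.
\end{enumerate}

\subsection{Notation}
Host graphs have a fixed vertex set $V$ of size $N$ and may have loops, so
they are simply symmetric relations on $V$. The graph $H$ has no loops, and
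$N_H(v)$ is the neighborhood of $v$ in $H$. If $\phi$ is a map defined on a
subset of $V(H)$, then $\phi_Y$ is its restriction to $Y$.

All probability spaces are finite. The uniform measure on $V$ is denoted by
$\pi$, and inequalities between measures are meant pointwise. Let $X$ and $Y$
be random variables, where $X$ takes values in the support of a probability
measure $\mu$. The \emph{conditional relative entropy} is
\begin{align*}
    D_\mu(X\mid Y)=\sum_{a,b}\PP(X=a,Y=b)\log\frac{\PP(X=a\mid Y=b)}{\mu(a)}.
\end{align*}
We omit $Y$ if it is constant, and we omit $\mu$ if it is the uniform
measure $\pi^k$ on $V^k$. Note that $D_\mu(X\mid Y)\leq c$ if the conditional
law of $X$ given $Y$ is always at most $2^c\mu$. The following facts are
standard, and Appendix \ref{app:entropy} recalls their proofs.

\begin{lemma}\label{lem:entropy}
Let $X,X',Y,Z$ be random variables and let $x$ be a random element of $V$.
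\begin{enumerate}[label=\upshape(\alph*)]
    \item\label{e:mono} $0\leq D_\mu(X\mid Y)\leq D_\mu(X\mid Y,Z)$.
    \item\label{e:chain}
    $D_{\mu\times\mu'}(X,X'\mid Y)=D_\mu(X\mid Y)+D_{\mu'}(X'\mid X,Y)$.
    \item\label{e:push} If the image of $\mu$ under a map $f$ is at most
    $2^c\nu$, where $\nu$ is a probability measure, then
    $D_\nu(f(X)\mid Y)\leq D_\mu(X\mid Y)+c$.
    \item\label{e:reveal}
    $D_\mu(X\mid Y,x)\leq D_\mu(X\mid Y)+D(x\mid X,Y)$.
    \item\label{e:count} If $X$ takes values in $\mathcal A\subseteq V^k$,
    then $|\mathcal A|\geq 2^{-D(X)}N^k$.
\end{enumerate}
\end{lemma}

\section{Many Monochromatic Cliques at Every Scale}\label{sec:frames}

This section carries out step \ref{I}. Fix an integer $\ell\geq 1$, a real
$0<\delta\leq 1/4$, and graphs $G_1,\dots,G_q$ on $V$, where $q\in\{1,2\}$.
Put $a_0=0$ and, for $s\in[\ell]$,
\begin{align}\label{eq:parameters}
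    T_s=2^{s+2}+\ell,\qquad
    a_s=2a_{s-1}+2T_s\log(1/\delta)+3,\qquad
    \Lambda=12\,\ell\log(1/\delta).
\end{align}
Since $\log(1/\delta)\geq 2$, for every $s\in[\ell]$ we have
\begin{align}\label{eq:as}
    \frac{a_s}{2^s}=\sum_{r=1}^s\frac{2T_r\log(1/\delta)+3}{2^r}
    \leq (8\ell+2\ell)\log(1/\delta)+3\leq\Lambda.
\end{align}

\subsection{Frames}
Let $\Omega_0=\{\varnothing\}$ and
$\Omega_s=\Omega_{s-1}\times\Omega_{s-1}\times V^{qT_s}$. We write an element
of $\Omega_s$ as
\begin{align*}
    \omega=(\omega',\omega'',w^1,\dots,w^q),\qquad\text{where }
    \omega',\omega''\in\Omega_{s-1}\text{ and }w^j\in V^{T_s}.
\end{align*}
For $j\in[q]$ put $\Gamma_j(\varnothing)=V$, and let $\Gamma_j(\omega)$
consist of those vertices of $\Gamma_j(\omega')\cap\Gamma_j(\omega'')$ that
are adjacent in $G_j$ to every entry of $w^j$. Finally, let
$S(\omega)=\bigcap_{j\in[q]}\Gamma_j(\omega)$.

\begin{definition}[Frame]\label{def:frame}
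Let $0\leq h\leq\ell$. A \emph{frame of height $h$} is a sequence
$\mu_0,\dots,\mu_h$, where $\mu_s$ is a probability measure on $\Omega_s$,
such that the following hold for every $s\in[h]$.
\begin{enumerate}[label=\upshape(F\arabic*)]
    \item\label{F:clique} If $\mu_s(\omega)>0$ and $j\in[q]$, then the
    entries of $w^j$ lie in $\Gamma_j(\omega')\cap\Gamma_j(\omega'')$, and
    entries in different positions are adjacent in $G_j$.
    \item\label{F:large} If $\mu_s(\omega)>0$, then
    $|S(\omega)|\geq 2^{-a_s}N$.
    \item\label{F:pair} The law of $(\omega',\omega'')$ under $\mu_s$ is at
    most $2^{a_s}(\mu_{s-1}\times\mu_{s-1})$.
    \item\label{F:many}
    $\mu_s\leq 2^{3T_sa_s}(\mu_{s-1}\times\mu_{s-1}\times\pi^{qT_s})$.
\end{enumerate}
\end{definition}

Property \ref{F:many} says that the cliques at level $s$ are drawn from a
dense family. Property \ref{F:pair} says that the two subtrees are not far
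from independent. The only obstruction to extending a frame is the following.

\begin{definition}[Blocked frame]
A nonempty set $R\subseteq V$ is \emph{$j$-sparse} if each of its vertices
has fewer than $2\delta|R|$ neighbors in $R$ in the graph $G_j$. For
$h<\ell$, an element $\omega\in\Omega_h$ is \emph{$j$-blocked} if
$S(\omega)$ contains a $j$-sparse set of size at least $2^{-a_{h+1}}N$. A
frame of height $h$ is \emph{$j$-blocked} if the $j$-blocked elements of
$\Omega_h$ have $\mu_h$-measure at least $1/4$.
\end{definition}

\subsection{Constructing a frame}

\begin{lemma}\label{lem:frame}
Either there is a frame of height $\ell$, or there is a frame of height
$h<\ell$ that is $j$-blocked for some $j\in[q]$.
\end{lemma}

\begin{proof}
There is a unique frame of height $0$, and it satisfies
$|S(\varnothing)|=2^{-a_0}N$. So it suffices to extend a frame
$\mu_0,\dots,\mu_{s-1}$, with $s\leq\ell$, that is not $j$-blocked for any
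$j$. Write $a=a_{s-1}$. As $q\leq 2$, the elements of $\Omega_{s-1}$ that are
not $j$-blocked for any $j$ have measure at least $1/2$. Let $\nu$ be
$\mu_{s-1}$ conditioned on these elements, so that $\nu\leq 2\mu_{s-1}$.

We first choose the two subtrees. Let $f(x)$ be the $\nu$-probability that
$x\in S(\omega)$. If $\omega'$ and $\omega''$ are independent with law
$\nu$, then the Cauchy--Schwarz inequality and \ref{F:large} give
\begin{align*}
    \EE\,\frac{|S(\omega')\cap S(\omega'')|}{N}
    =\frac1N\sum_{x\in V}f(x)^2
    \geq\Big(\frac1N\sum_{x\in V}f(x)\Big)^2\geq 2^{-2a}.
\end{align*}
The ratio on the left is at most $1$. Hence the event
\begin{align}\label{eq:meet}
    |S(\omega')\cap S(\omega'')|\geq 2^{-2a-1}N
\end{align}
has probability at least $2^{-2a-1}$. We sample $(\omega',\omega'')$ from
$\nu\times\nu$ conditioned on \eqref{eq:meet}. Its law is at most
$2^{2a+3}(\mu_{s-1}\times\mu_{s-1})$, which gives \ref{F:pair}.

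Next we choose the $qT_s$ entries of $w^1,\dots,w^q$ one after another. We
maintain a set $S$, initially $S(\omega')\cap S(\omega'')$. To choose an
entry of $w^j$, pick a uniformly random vertex among those vertices of $S$
that have at least $\delta|S|$ neighbors in $S$ in the graph $G_j$. Then
replace $S$ by the set of these neighbors. At all times,
\eqref{eq:parameters} and \eqref{eq:meet} yield
\begin{align}\label{eq:S}
    |S|\geq 2^{-2a-1}\delta^{2T_s}N=4\cdot 2^{-a_s}N.
\end{align}

We claim that at least half of the vertices of $S$ are eligible in each step.
Otherwise the ineligible vertices form a set $R$ with
$|R|>|S|/2\geq 2^{-a_s}N$, and each of them has fewer than
$\delta|S|<2\delta|R|$ neighbors in $R$ in the graph $G_j$. Then $R$ is a
$j$-sparse subset of $S(\omega')$. So $\omega'$ is $j$-blocked, contrary to
the choice of $\nu$.

Thus the process never gets stuck. Let $\mu_s$ be the law of
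$\omega=(\omega',\omega'',w^1,\dots,w^q)$. Property \ref{F:clique} holds by
construction. The final set $S$ is contained in $S(\omega)$, so \eqref{eq:S}
gives \ref{F:large}. By the claim and \eqref{eq:S}, the conditional law of
each entry given all earlier choices is at most $2^{a_s}\pi$. Together with
\ref{F:pair} and $qT_s+1\leq 3T_s$, this gives \ref{F:many}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We need two lemmas, which correspond to steps \ref{II} and \ref{III}.

\subsection{Embedding one degree class}
The first lemma extends a random partial homomorphism to a set $U$ of
vertices of bounded degree, given a random clique about which the
homomorphism does not reveal too much. It adapts the algorithm of
\cite[Section 2.1]{DS26}, so we defer its proof to Appendix \ref{app:class}.

\begin{lemma}\label{lem:class}
Let $G$ be a graph on $V$, let $\theta>0$, and let $T$ be a positive integer.
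Let $A$ and $U$ be disjoint sets of vertices of a graph $H$, where every
vertex of $U$ has degree less than $T/4$ in $H$. Let $\sigma$ be a random
variable with values in the support of a probability measure $\lambda$, and
let $C(\sigma)\subseteq V$ be a set determined by $\sigma$. Suppose that a
random tuple $w=(w_1,\dots,w_T)$ and a random homomorphism
$\phi\colon H[A]\to G$ satisfy the following.
\begin{enumerate}[label=\upshape(\arabic*)]
    \item\label{c:adj} The vertices $w_1,\dots,w_T$ lie in $C(\sigma)$, and
    $w_i$ is adjacent to $w_{i'}$ whenever $i\neq i'$. Every value of $\phi$
    lies in $C(\sigma)$ and is adjacent to all of $w_1,\dots,w_T$.
    \item\label{c:info} For every $v\in U$ the set $Y=N_H(v)\cap A$ satisfies
    \begin{align*}
        D_{\lambda\times\pi^T}(\sigma,w\mid\phi_Y)\leq\theta\,(|Y|+T/2).
    \end{align*}
\end{enumerate}
Then, using additional randomness, $\phi$ can be extended to a random
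homomorphism $H[A\cup U]\to G$ with values in $C(\sigma)$. Moreover, there is
a fixed ordering $v_1,v_2,\dots$ of $U$ such that for every $k$
\begin{align}\label{eq:cost}
    D\big(\phi(v_k)\mid\sigma,\phi_A,\phi(v_1),\dots,\phi(v_{k-1})\big)
    \leq\theta.
\end{align}
\end{lemma}

\subsection{Embedding Lemma}
We keep the notation of Section \ref{sec:frames}.

\begin{lemma}[Embedding Lemma]\label{lem:embedding}
Let $1\leq\Delta<2^\ell$ and $j\in[q]$, and let $\mu_0,\dots,\mu_h$ be a
frame. Suppose that one of the following holds.
\begin{enumerate}[label=\upshape(\Alph*)]
    \item\label{full} $h=\ell$.
    \item\label{capped} $h<\ell$ and, with $\mu_h$-probability at least
    $1/4$, the set $\Gamma_j(\omega)$ contains a set $R$ of size at least
    $2^{-a_{h+1}}N$ in which each vertex is adjacent in $G_j$ to all but at
    most $|R|/(2\Delta)$ vertices of $R$.
\end{enumerate}
Then every graph $H$ with $m$ edges and maximum degree at most $\Delta$
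satisfies $t(H,G_j)\geq 2^{-32\Lambda m}$.
\end{lemma}

\begin{proof}
Isolated vertices do not affect $t(H,G_j)$, so we assume that there are none.
Partition $V(H)$ into the classes
\begin{align*}
    U_s=\{v:\ 2^{s-1}\leq\deg_H(v)<2^s\},\qquad s\in[\ell],
\end{align*}
and put $A_s=\bigcup_{r>s}U_r$. For $s=h,h-1,\dots,0$ we construct a random
element $\omega_s$ of the support of $\mu_s$ and a random homomorphism
$\phi\colon H[A_s]\to G_j$ with values in $\Gamma_j(\omega_s)$, such that
\begin{align}
    D(\phi)&\leq 8\Lambda\sum_{r>s}2^r|U_r|,\label{eq:total}\\
    D_{\mu_s}(\omega_s\mid\phi_Y)&\leq 2^s\Lambda\,(8|Y|+h-s+1)
    \qquad\text{for every }Y\subseteq A_s.\label{eq:reveal}
\end{align}
This suffices. Indeed, $A_0=V(H)$ and
$\sum_r2^r|U_r|\leq\sum_v2\deg_H(v)=4m$, so for $s=0$ we obtain
$D(\phi)\leq 32\Lambda m$. Lemma \ref{lem:entropy}\ref{e:count} then gives
the assertion.

\medskip\noindent\emph{The start.}
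In case \ref{full} the set $A_h$ is empty, and we let $\omega_h$ have law
$\mu_h$. In case \ref{capped} we let $\omega_h$ have law $\mu_h$ conditioned
on the event described there, so that $D_{\mu_h}(\omega_h)\leq 2$. For each
value of $\omega_h$ fix a corresponding set $R$. Embed the vertices of $A_h$
in a fixed order, sending each one to a uniformly random vertex of $R$ that
is adjacent to the images of its earlier neighbors. There are always at least
$|R|/2$ choices. Hence, by \eqref{eq:as}, every $v\in A_h$ satisfies
\begin{align*}
    D\big(\phi(v)\mid\omega_h,\text{ all earlier values of }\phi\big)
    \leq a_{h+1}+1\leq 8\cdot 2^h\Lambda.
\end{align*}
Now \eqref{eq:total} follows from parts \ref{e:mono} and \ref{e:chain} of
Lemma \ref{lem:entropy}. Given $Y\subseteq A_h$, reveal the images of its
vertices in the same order. Parts \ref{e:mono} and \ref{e:reveal} give
$D_{\mu_h}(\omega_h\mid\phi_Y)\leq 2+8\cdot 2^h\Lambda|Y|$, which implies
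\eqref{eq:reveal}.

\medskip\noindent\emph{Embedding the class $U_s$.}
Suppose that $\omega_s=(\omega',\omega'',w^1,\dots,w^q)$ and $\phi$ have been
constructed for some $s\geq 1$. We apply Lemma \ref{lem:class} with $G=G_j$,
$A=A_s$, $U=U_s$, $T=T_s$, $w=w^j$ and
\begin{align*}
    \sigma=(\omega',\omega''),\quad
    \lambda=\mu_{s-1}\times\mu_{s-1},\quad
    C(\sigma)=\Gamma_j(\omega')\cap\Gamma_j(\omega''),\quad
    \theta=8\cdot 2^s\Lambda.
\end{align*}
The vertices of $U_s$ have degree less than $2^s\leq T_s/4$, and $\sigma$
lies in the support of $\lambda$ by \ref{F:pair}. Condition \ref{c:adj}
follows from \ref{F:clique} and the fact that $\phi$ takes values in
$\Gamma_j(\omega_s)$. For condition \ref{c:info}, let $Y\subseteq A_s$. By
\ref{F:many}, Lemma \ref{lem:entropy}\ref{e:push}, \eqref{eq:as} and
\eqref{eq:reveal},
\begin{align*}
    D_{\lambda\times\pi^{T_s}}(\sigma,w^j\mid\phi_Y)
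    &\leq D_{\mu_s}(\omega_s\mid\phi_Y)+3T_sa_s\\
    &\leq 2^s\Lambda\,(8|Y|+h-s+1+3T_s)\leq\theta\,(|Y|+T_s/2),
\end{align*}
where we used $h-s+1\leq\ell\leq T_s$. So $\phi$ extends to
$A_{s-1}=A_s\cup U_s$, with values in $C(\sigma)$. By \eqref{eq:cost} and the
chain rule, $D(\phi)$ increases by at most $\theta|U_s|$. This proves
\eqref{eq:total} for $s-1$.

\medskip\noindent\emph{Discarding a subtree.}
Let $Y\subseteq A_{s-1}$. By \ref{F:pair} and Lemma
\ref{lem:entropy}\ref{e:push},
\begin{align*}
    D_\lambda(\sigma\mid\phi_{Y\cap A_s})
    \leq D_{\mu_s}(\omega_s\mid\phi_{Y\cap A_s})+a_s
    \leq 2^s\Lambda\,(8|Y\cap A_s|+h-s+2).
\end{align*}
Reveal the images of the vertices of $Y\cap U_s$ in the order given by Lemma
\ref{lem:class}. By \eqref{eq:cost} and parts \ref{e:mono} and \ref{e:reveal}
of Lemma \ref{lem:entropy}, each of them adds at most $\theta$ to the
left-hand side. Therefore
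\begin{align}\label{eq:before}
    D_\lambda(\sigma\mid\phi_Y)\leq 2^s\Lambda\,(8|Y|+h-s+2).
\end{align}
Let $\omega_{s-1}$ be $\omega'$ or $\omega''$ according to a fair coin $\xi$
that is independent of everything else. Then $\omega_{s-1}$ lies in the
support of $\mu_{s-1}$, and $\phi$ takes values in
$C(\sigma)\subseteq\Gamma_j(\omega_{s-1})$. Using parts \ref{e:mono} and
\ref{e:chain} of Lemma \ref{lem:entropy}, we get
\begin{align*}
    D_{\mu_{s-1}}(\omega_{s-1}\mid\phi_Y)
    &\leq D_{\mu_{s-1}}(\omega_{s-1}\mid\phi_Y,\xi)\\
    &=\tfrac12 D_{\mu_{s-1}}(\omega'\mid\phi_Y)
     +\tfrac12 D_{\mu_{s-1}}(\omega''\mid\phi_Y)
    \leq\tfrac12 D_\lambda(\sigma\mid\phi_Y).
\end{align*}
Together with \eqref{eq:before}, this is \eqref{eq:reveal} for $s-1$, and the
induction is complete.
\end{proof}

The main theorem follows by combining the frame with the Embedding Lemma.

\begin{proof}[Proof of Theorem \ref{thm:main}]
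Consider a $2$-coloring of the complete graph on $V$. Let $G_1$ be the red
graph with a loop added at every vertex, and let $G_2$ be the blue graph.
Thus $G_1$ and $G_2$ partition $V\times V$. Put
\begin{align*}
    q=2,\qquad \ell=\lfloor\log\Delta\rfloor+1,\qquad
    \delta=\frac{1}{4\Delta}.
\end{align*}
Then $\Delta<2^\ell$ and $\Lambda\leq 12\log^2(4\Delta)$.

Apply Lemma \ref{lem:frame}. If it gives a frame of height $\ell$, then
condition \ref{full} of Lemma \ref{lem:embedding} holds, and we take $j=1$.
Otherwise it gives a frame of height $h<\ell$ that is $i$-blocked for some
$i\in\{1,2\}$, and we take $j=3-i$. In an $i$-sparse set $R$, each vertex is
adjacent in $G_j$ to all but fewer than $2\delta|R|=|R|/(2\Delta)$ vertices
of $R$. Since $S(\omega)\subseteq\Gamma_j(\omega)$, condition \ref{capped}
holds. In both cases Lemma \ref{lem:embedding} yields
\begin{align*}
    t(H,G_j)\geq 2^{-32\Lambda m}\geq 2^{-400\,m\log^2(4\Delta)}.
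\end{align*}
Let $n=|V(H)|$. At most $\binom n2N^{n-1}$ maps $V(H)\to V$ fail to be
injective, and every injective homomorphism to $G_j$ is a monochromatic
labeled copy of $H$. Consequently
\begin{align*}
    \frac{M_H(N)}{N^n}\geq 2^{-400\,m\log^2(4\Delta)}-\frac1N\binom n2,
\end{align*}
and letting $N\to\infty$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:dense}}\label{sec:dense}

In a locally dense graph the construction of a frame cannot be blocked.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Put $q=1$, $G_1=G$, $\ell=\lfloor\log\Delta\rfloor+1$ and $\delta=p/2$. Then
$\Delta<2^\ell\leq 2\Delta$ and $\Lambda\leq 12\log(2\Delta)\log(2/p)$. By
\eqref{eq:as}, every $s\in[\ell]$ satisfies
\begin{align*}
    2^{-a_s}\geq 2^{-2\Delta\Lambda}\geq(p/2)^{24\Delta\log(2\Delta)}=\eps.
\end{align*}
A set $R$ of at least $\eps N$ vertices spans at least $p|R|^2/2$ edges. So
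one of its vertices has at least $p|R|=2\delta|R|$ neighbors in $R$, and $R$
is not $1$-sparse. Hence no frame is $1$-blocked, and Lemma \ref{lem:frame}
provides a frame of height $\ell$. By Lemma \ref{lem:embedding},
\begin{align*}
    t(H,G)\geq 2^{-32\Lambda m}\geq(p/2)^{400\,m\log(2\Delta)},
\end{align*}
as required.
\end{proof}

\section{Concluding remarks}

The color $j$ in the proof of Theorem \ref{thm:main} depends only on the
coloring and on $\Delta$. So a single color contains all graphs of maximum
degree at most $\Delta$ with the stated density. The number of colors enters
in an essential way only once, when we deduce from the sparseness of one
color that the other is almost complete. With three colors this deduction
fails, and so does the theorem \cite{CFS20}.

The two logarithmic factors have different origins. One is
$\log(1/\delta)$, the price of one step of the neighborhood chase, and
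\eqref{eq:fox} shows that such a factor is needed. The other is the number
$\ell$ of levels of the tree, all of which contribute about equally to the
sum in \eqref{eq:as}. We know of no coloring that forces this second factor,
and we expect that Fox's example has the right order of magnitude.

\begin{conj}
There is a constant $C$ such that every graph $H$ with $m\geq 2$ edges
satisfies
\begin{align*}
    c_H\geq 2^{-Cm\log m}.
\end{align*}
\end{conj}

\appendix

\section{Proof of Lemma \ref{lem:entropy}}\label{app:entropy}

\begin{proof}
We use basic properties of relative entropy, for which see
\cite[Chapter 2]{CT06}. The quantity $D_\mu(X\mid Y)$ is an average of
relative entropies, so it is nonnegative. The difference
$D_\mu(X\mid Y,Z)-D_\mu(X\mid Y)$ is the conditional mutual information of
$X$ and $Z$ given $Y$, which is also nonnegative. This proves \ref{e:mono}.
Part \ref{e:chain} follows by writing
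\begin{align*}
    \PP(X=a,X'=a'\mid Y=b)=\PP(X=a\mid Y=b)\,\PP(X'=a'\mid X=a,Y=b)
\end{align*}
inside the logarithm.

For \ref{e:push}, let $\bar\mu$ be the image of $\mu$ under $f$. The log-sum
inequality gives $D_{\bar\mu}(f(X)\mid Y)\leq D_\mu(X\mid Y)$, and replacing
$\bar\mu$ by $\nu$ increases each logarithm by at most $c$. For
\ref{e:reveal}, expand $D_{\mu\times\pi}(X,x\mid Y)$ by \ref{e:chain} in both
orders to obtain
\begin{align*}
    D(x\mid Y)+D_\mu(X\mid Y,x)=D_\mu(X\mid Y)+D(x\mid X,Y),
\end{align*}
and use $D(x\mid Y)\geq 0$. Finally, in \ref{e:count} the entropy of $X$
equals $k\log N-D(X)$ and is at most $\log|\mathcal A|$.
\end{proof}

\section{Proof of Lemma \ref{lem:class}}\label{app:class}

The division into rounds and the use of maximal independent sets are taken
from \cite{DS26}. Their count of bad tuples is replaced here by a potential
function.

\begin{proof}
For $0\leq i\leq T$ put $W_i=(\sigma,w_1,\dots,w_i)$ and
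$\lambda_i=\lambda\times\pi^i$. We proceed in rounds $i=T,T-1,\dots,1$. In
round $i$ we embed a set $I_i\subseteq U$, which will not be random. For
$0\leq i\leq T$ let $B_i=A\cup\bigcup_{k>i}I_k$, so that $B_i$ is the domain
of $\phi$ before round $i$. We maintain the following property.
\begin{enumerate}
    \item[$(*_i)$] The map $\phi$ is a homomorphism $H[B_i]\to G$, and its
    values lie in $C(\sigma)$ and are adjacent to $w_1,\dots,w_i$.
\end{enumerate}
Property $(*_T)$ holds by \ref{c:adj}. For $v\in U\setminus B_i$ let $Y_i(v)$
be the restriction of $\phi$ to $N_H(v)\cap B_i$, and for $i\geq 1$ consider
the real number
\begin{align*}
    c_i(v)=D\big(w_i\mid W_{i-1},Y_i(v)\big).
\end{align*}
Call $v$ \emph{active} in round $i$ if $c_i(v)\leq\theta$. Let $I_i$ be a
maximal independent set in the subgraph of $H$ induced by the active
vertices. Go through the vertices $v\in I_i$ in a fixed order and, using
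fresh randomness, draw $\phi(v)$ from the conditional law of $w_i$ given the
current values of $W_{i-1}$ and $Y_i(v)$.

The triples $(W_{i-1},Y_i(v),\phi(v))$ and $(W_{i-1},Y_i(v),w_i)$ have the
same law. By \ref{c:adj} and $(*_i)$, the vertex $w_i$ lies in $C(\sigma)$
and is adjacent to $w_1,\dots,w_{i-1}$ and to all values of $Y_i(v)$. Hence
the same is true of $\phi(v)$. Since $I_i$ is independent, $(*_{i-1})$
follows. Moreover, $\phi(v)$ depends on the past only through $W_{i-1}$ and
$Y_i(v)$, and therefore
\begin{align}\label{eq:past}
    D\big(\phi(v)\mid\sigma,w,\text{ all earlier values of }\phi\big)
    =c_i(v)\leq\theta.
\end{align}
By Lemma \ref{lem:entropy}\ref{e:mono}, this gives \eqref{eq:cost} for the
order in which the vertices are embedded.

It remains to show that every vertex of $U$ is embedded. Suppose that
$v\in U\setminus B_0$, and put $\Psi_i=D_{\lambda_i}(W_i\mid Y_i(v))$ for
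$0\leq i\leq T$. By the chain rule,
\begin{align*}
    \Psi_i=D_{\lambda_{i-1}}\big(W_{i-1}\mid Y_i(v)\big)+c_i(v).
\end{align*}
We pass from $Y_i(v)$ to $Y_{i-1}(v)$ by revealing the images of the vertices
of $N_H(v)\cap I_i$, in the order in which they were embedded. By
\eqref{eq:past} and parts \ref{e:mono} and \ref{e:reveal} of Lemma
\ref{lem:entropy},
\begin{align*}
    \Psi_{i-1}\leq D_{\lambda_{i-1}}\big(W_{i-1}\mid Y_i(v)\big)
    +\theta\,|N_H(v)\cap I_i|.
\end{align*}
Thus $c_i(v)\leq\Psi_i-\Psi_{i-1}+\theta|N_H(v)\cap I_i|$. Summing over $i$
and using $\Psi_0\geq 0$ and \ref{c:info}, we obtain
\begin{align*}
    \sum_{i=1}^Tc_i(v)\leq\Psi_T+\theta\,|N_H(v)\cap U|
    \leq\theta\,\big(\deg_H(v)+T/2\big).
\end{align*}
All terms of this sum are nonnegative, so $v$ is inactive in at most
$\deg_H(v)+T/2$ rounds. In each round $i$ in which $v$ is active, the
maximality of $I_i$ forces a neighbor of $v$ to be embedded. So $v$ is active
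in at most $\deg_H(v)$ rounds. Altogether $T\leq 2\deg_H(v)+T/2$, which
contradicts $\deg_H(v)<T/4$.
\end{proof}

\end{document}
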